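\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\tilde}{\widetilde}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
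\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Subconvexity on the cubic metaplectic cover]{Subconvexity for Whittaker coefficients on the cubic metaplectic cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field containing the cube roots of unity. We prove that the normalized $m$th Whittaker coefficient of a cusp form on the triple cover of $\SL_2$ over $F$ is $O(N(m)^{1/4-\delta})$ for some $\delta>0$. This is the cubic analogue of the theorem of Iwaniec and Duke on forms of half-integral weight. We also obtain a subconvex bound, in the twisting parameter, for Kubota's Dirichlet series of cubic Gauss sums. The proof expresses squares of coefficients as periods of a theta function on $\Sp_4$, and bounds these periods by effective equidistribution and amplification.
\end{abstract}

\maketitle

\section{Introduction}

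Whittaker coefficients on metaplectic covers are well understood locally and poorly understood globally. Locally there is a Casselman--Shalika formula \cite{CO,McN}, built on the Weyl group action of Chinta--Gunnells \cite{CG}, and Chinta--Gunnells--Pusk\'as \cite{CGP} have expressed it through metaplectic Demazure--Lusztig operators. These formulas take a local Whittaker functional as input. On a cover such functionals are not unique, and the local theory does not say which one an automorphic form selects. The global coefficients are therefore not Euler products, and even their size is an open problem.

The problem already arises for $\SL_2$. Normalize the coefficients $a(m)$ of a cusp form so that their mean square is bounded. One expects $a(m)\ll N(m)^\epsilon$ for squarefree $m$. The Kuznetsov formula and Weil's bound for Kloosterman sums give only $N(m)^{1/4+\epsilon}$. The coefficients of Eisenstein series are Kubota's Dirichlet series \cite{Ku}, the Weyl group multiple Dirichlet series of rank one, and for them the exponent $1/4$ is the convexity bound.

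Three lines of earlier work bear on this barrier. The first concerns the double cover, where it was broken by Iwaniec \cite{Iw} and Duke \cite{Du}. Their method rests on the explicit evaluation of Sali\'e sums. One can also pass through Waldspurger's formula \cite{Wa} and subconvexity for $L$-functions. Neither tool is available for higher covers.

The second concerns the triple cover. Patterson \cite{Pa} computed the coefficients of the cubic theta function, and there are strong results on averages, such as those of Heath-Brown--Patterson \cite{HBP}, Livn\'e--Patterson \cite{LP} and Dunn \cite{Dunn}. Individual coefficients of cusp forms have resisted these methods. The lack of good pointwise bounds, and of a formula of Waldspurger type, is discussed in \cite[\S1.2]{Dunn}.

The third begins with an identity of Duke--Iwaniec \cite{DI}, which turns a Kloosterman sum with cubic character into an exponential sum with cubic phase. Ginzburg--Rallis--Soudry \cite{GRS} described the image of the cubic Shimura lift by a period against a theta function, restricted along $\Sym^3\colon\SL_2\to\Sp_4$. Mao--Rallis \cite{MR} reproved this with a relative trace formula based on the Duke--Iwaniec identity; see also Friedberg--Offen \cite{FO}.

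In this paper we break the barrier for the triple cover. Over any number field $F$ containing the cube roots of unity, we prove that there is $\delta>0$ such that
\begin{equation}\label{eq:main}
a(m)\ll N(m)^{1/4-\delta}
\end{equation}
for every cusp form and all $m$ prime to a fixed finite set of places, squarefree or not (Theorem \ref{thm:main} and Corollary \ref{cor:fixed}). We deduce a subconvex bound for Kubota's series (Corollary \ref{cor:classical}). To our knowledge this is the first improvement on the exponent $1/4$ over a number field for any cover of degree greater than two, apart from coefficients that are known explicitly.

The proof has two parts. We first extend the comparison of Mao--Rallis to an exact formula that is uniform in $m$ (Theorem \ref{thm:identity}). It writes a sum of squares of coefficients as $N(m)^{1/2}$ times an integral of a \emph{fixed} theta function along an orbit of $\SL_2$ in $\Sp_4$. Only the orbit depends on $m$. We then show that this integral decays like a power of $N(m)$ (Theorem \ref{thm:decay}).

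For the double cover the corresponding orbits are orbits of tori. Here they are orbits of a maximal semisimple subgroup, so the effective equidistribution theorem of Einsiedler--Margulis--Mohammadi--Venkatesh \cite{EMMV} applies. The idea of bounding periods by combining equidistribution with amplification is due to Venkatesh \cite{Ve}, and the Hecke relation behind our amplifier is the one used by Duke--Friedlander--Iwaniec \cite{DFI}. The theta function just fails to be integrable along the orbits, and we control it near the cusp by adapting the height inequalities of Eskin--Margulis--Mozes \cite{EMM}.

\section{Notation}\label{sec:notation}

Let $F$ be a number field containing a primitive cube root of unity $\zeta$, and let $\A$ be its ring of adeles. All infinite places of $F$ are complex. For a finite place $v$ we write $\OO_v$, $\varpi_v$ and $q_v$ for the ring of integers, a uniformizer and the order of the residue field. Fix a nontrivial character $\psi$ of $F\bs\A$, and use self-dual additive measures. Let $S$ be a finite set of places containing the infinite places, those dividing $6$, and those where $\psi$ does not have conductor $\OO_v$. Throughout, $\m$ and $\dd$ are nonzero integral ideals prime to $S$.

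Put $H=\SL_2$, $[H]=H(F)\bs H(\A)$, $K_v=H(\OO_v)$ and $K^S=\prod_{v\notin S}K_v$. We give $[H]$ and each $K_v$ with $v\notin S$ volume one. Write $n(x)$ and $n^-(x)$ for the upper and lower unipotent matrices with entry $x$.

Let $\tilde H(\A)$ be the triple cover of $H(\A)$; we refer to \cite{KP} for its basic properties. It splits uniquely and compatibly over $H(F)$, over the two unipotent groups, and over $K_v$ for $v\notin S$. We identify these groups with their lifts. Conjugation by $\GL_2(\A)$ lifts to the cover and respects the lifts of unipotent elements. In the cover define
\[
w(c)=n(-1/c)\,n^-(c)\,n(-1/c),\qquad h(a)=w(1)^{-1}w(a).
\]
These lie over $\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$ and $\diag(a,a^{-1})$. Locally $h(a)h(b)=(a,b)h(ab)$, where $(\,,\,)$ is the cubic Hilbert symbol or its inverse. Since $-1$ is a cube, $(a,a)=1$.

Fix an embedding $\mu_3\to\C^\times$. A function on the cover is \emph{genuine} if $\mu_3$ acts on it by this embedding, and \emph{anti-genuine} if $\mu_3$ acts by the inverse. Let $L^2_{\mathrm{gen}}$ be the space of square-integrable genuine functions on $H(F)\bs\tilde H(\A)$. An anti-genuine test function $f$ acts on it by $R(f)u(g)=\int_{H(\A)}f(g')u(gg')\,dg'$.

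For $v\notin S$ and $j\geq0$, let $K_{v,j}$ be the conjugate of $K_v$ by $\diag(\varpi_v^j,1)$. It lies over the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $a,d\in\OO_v$, $b\in\varpi_v^j\OO_v$ and $c\in\varpi_v^{-j}\OO_v$. Let $e_{v,j}$ be the anti-genuine function supported on $\mu_3K_{v,j}$ and equal to $1$ on $K_{v,j}$. Put $e_\m=\bigotimes_{v\notin S}e_{v,v(\m)}$. For anti-genuine $f\in C_c^\infty(\tilde H(F_S))$ we define a bounded functional on $L^2_{\mathrm{gen}}$ by
\begin{equation}\label{def:W}
W_{f,\m}(u)=\int_{F\bs\A}\bigl(R(f\otimes e_\m)u\bigr)(n(x))\,\psi(-x)\,dx.
\end{equation}
When $\m=(m)$, conjugation by $\diag(m,1)$ turns this into the $m$th Whittaker coefficient of a form of fixed level (see Section \ref{sec:whittaker}). Our aim is to bound the norm $\|W_{f,\m}\|$.

Next we introduce the theta function. Let $V$ be the space of binary cubic forms $p=p_1X^3+3p_2X^2Y+3p_3XY^2+p_4Y^3$, with the symplectic form
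\[
\langle p,p'\rangle=p_4p_1'-p_1p_4'+3p_2p_3'-3p_3p_2'.
\]
Let $G=\Sp(V)$. The substitution $X\mapsto aX+cY$, $Y\mapsto bX+dY$ defines an embedding $\iota\colon H\to G$. The Heisenberg group of $V$ acts on Schwartz functions of two variables by
\begin{equation}\label{def:rho}
\rho(p)\phi(c,y)=\psi\bigl(p_1(c+\tfrac12p_4)+3p_2(y-\tfrac12p_3)\bigr)\,\phi(c+p_4,\,y-p_3).
\end{equation}
Let $\omega$ be the Weil representation of the double cover of $G(\A)$, so that $\omega(x)\rho(p)\omega(x)^{-1}=\rho(xp)$, and put $\theta_\phi(x)=\sum_{(c,y)\in F^2}\omega(x)\phi(c,y)$.

The double cover splits over $\iota(H(\A))$ \cite{GRS}, and we regard $\omega$ as a representation of $H(\A)$. The groups $H(F)$ and $K_v$ ($v\notin S$) are perfect. Hence $\theta_\phi$ is left invariant under $H(F)$, and $K_v$ fixes $\phi_{v,0}=\one_{\OO_v\times\OO_v}$. The usual formulas for the Siegel parabolic give
\begin{equation}\label{eq:unip}
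\omega(n(t))\phi(c,y)=\psi(3y^2t+3cyt^2+c^2t^3)\,\phi(c,y+ct).
\end{equation}

For $v\notin S$ and $j\geq0$ put
\begin{equation}\label{def:phij}
\phi_{v,j}=\int_{\varpi_v^{-j}\OO_v}\rho(aX^3)\phi_{v,0}\,da=q_v^j\,\one_{\varpi_v^j\OO_v\times\OO_v}.
\end{equation}
Given a Schwartz function $\phi$ on $F_S^2$, let $\Theta_{\phi,\m}$ be the restriction to $[H]$ of the theta function attached to $N(\m)^{-1/2}\,\phi\otimes\bigotimes_{v\notin S}\phi_{v,v(\m)}$. Define the \emph{theta period}
\begin{equation}\label{def:period}
\Pi(\phi,\m)=\int_{K^S}\int_{F\bs\A}\Theta_{\phi,\m}(n(t)k)\,\psi(-3t)\,dt\,dk.
\end{equation}

\begin{theorem}\label{thm:identity}
Suppose $f$ is supported in a sufficiently small neighborhood of $\mu_3$. Then there is $\phi\in C_c^\infty(F_S^2)$ such that for every $\m$,
\[
\sum_{\substack{\dd\mid\m\\ \m/\dd\ \mathrm{cubefree}}}N(\dd)\,\|W_{f,\dd}\|^2
=N(\m)^{1/2}\prod_{v\mid\m}(1+q_v^{-1})\cdot\Pi(\phi,\m).
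\]
\end{theorem}

\begin{theorem}\label{thm:decay}
There is $\eta>0$, depending only on $F$, such that for every Schwartz function $\phi$ on $F_S^2$ we have $\Pi(\phi,\m)\ll_\phi N(\m)^{-\eta}$.
\end{theorem}

Theorem \ref{thm:identity} is proved in Section \ref{sec:identity}, after the local work of Section \ref{sec:local}. Theorem \ref{thm:decay} is proved in Section \ref{sec:decay}. Implied constants may always depend on $F$, $\psi$ and $S$, but never on $\m$.

\section{Basic properties of the local integrals}\label{sec:local}

Put $D(y)=y^3-3y$, so that $D(z+z^{-1})=z^3+z^{-3}$. Over $F_v$ or $F_S$, and for invertible $c$, define
\begin{align*}
I_c(\phi)&=\int\phi(c,y)\,\psi(D(y)/c)\,dy,\\
J_c(\Phi)&=|c|^{-1}\iint\Phi\bigl(n(a/c)w(c)n(d/c)\bigr)\,\psi\bigl((a+d)/c\bigr)\,da\,dd .
\end{align*}
Here $\phi$ is a Schwartz function and $\Phi$ is a test function on the cover. In this section we match these two families of integrals, first outside $S$ (Proposition \ref{prop:good}) and then at $S$ (Proposition \ref{prop:bad}).

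The argument of $\Phi$ lies over $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, where $b=(ad-1)/c$. For invertible $a$ we have $n^-(c/a)=n(a/c)w(c/a)n(a/c)$ and $w(c/a)h(a)=(c,a)w(c)$. Therefore
\begin{equation}\label{eq:bruhat}
n^-(c/a)\,h(a)\,n(b/a)=(c,a)\,n(a/c)\,w(c)\,n(d/c).
\end{equation}

Until Proposition \ref{prop:bad} we fix $v\notin S$, drop it from the notation, and put $k=v(c)$. Congruences are modulo $\varpi$. Let $\chi$ and $\chi_2$ be characters of order $3$ and $2$ of the residue field, extended by zero. Note that $\chi_2(-3)=1$. Define
\[
\Kl_j(c)=\begin{cases}0&\text{if }k<-j,\\ 1&\text{if }k=-j,\\
\int_{\OO^\times}\chi(a)^{j+k}\,\psi\bigl((a+a^{-1})/c\bigr)\,da&\text{if }k>-j.\end{cases}
\]
The substitution $a\mapsto a^{-1}$ shows that this does not depend on the choice of $\chi$.

\begin{lemma}\label{lem:kloosterman}
We have $J_c(e_j)=q^{-j}\Kl_j(c)$.
\end{lemma}

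\begin{proof}
Put $c'=\varpi^jc$. By conjugation, the value of $e_j$ in the integrand is $e_0(n(a/c')w(c')n(d/c'))$. This vanishes unless $a,d,c'\in\OO$ and $ad-1\in c'\OO$. If $c'$ is a unit, it equals $1$ for all $a,d\in\OO$, and the claim follows. Otherwise $a$ is a unit, and by \eqref{eq:bruhat} the value is $\chi(a)^{\pm(j+k)}$. The variable $d$ runs over $a^{-1}+c'\OO$, where $\psi(d/c)$ is constant, and $|c'/c|=q^{-j}$.
\end{proof}

We compare these integrals with
\[
A(c)=\int_\OO\psi(D(y)/c)\,dy,\qquad B(c)=\int_\OO\chi_2(y^2-4)\,\psi(D(y)/c)\,dy.
\]
The relation between $A$ and $\Kl_j$ in the next lemma is the Duke--Iwaniec identity \cite{DI}; for $k\geq2$ see also \cite{FO}.

\begin{lemma}\label{lem:DI}
\begin{enumerate}[(i)]
\item Let $k\leq0$. Then $A(c)=1$ and $B(c)=-q^{-1}$. If $j+k>0$, then $\Kl_j(c)$ is $1-q^{-1}$ when $3\mid j+k$, and $0$ otherwise.
\item Let $k=1$. Then $\Kl_j(c)$ is $B(c)-A(c)$ when $3\mid j+1$, and $A(c)$ otherwise.
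\item Let $k\geq2$. Then $\Kl_j(c)=A(c)=B(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), let $\kappa_0$ and $\kappa_1$ be the values of $\Kl_j(c)$ in the two cases, with trivial and nontrivial character respectively. An element $y\in\mathbb F_q$ can be written as $z+z^{-1}$ in $1+\chi_2(y^2-4)$ ways with $z\in\mathbb F_q^\times$, and in $1-\chi_2(y^2-4)$ ways with $z\in\mathbb F_{q^2}$ of norm one. The first parametrization gives $A+B=\kappa_0+2\kappa_1$. Since $3\nmid q+1$, cubing permutes the elements of norm one. So the second gives
\[
A-B=\int_\OO\bigl(1-\chi_2(y^2-4)\bigr)\psi(y/c)\,dy=-\int_\OO\bigl(1+\chi_2(y^2-4)\bigr)\psi(y/c)\,dy=-\kappa_0 .
\]
Hence $A=\kappa_1$ and $B-A=\kappa_0$.

For (iii), average over translations by $\varpi^{k-1}\OO$. Only $a\equiv\pm1$ and $y\equiv\pm1$ contribute, and there $\chi(a)=\chi_2(y^2-4)=1$. On $z\equiv\pm1$, the maps $a=z^3$ and $y=\zeta z+(\zeta z)^{-1}$ are measure-preserving bijections onto these two sets, and $a+a^{-1}=D(y)$.
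\end{proof}

Put $\Psi_0=\phi_0$, and $\Psi_j=(1+q^{-1})\int_K\omega(g)\phi_j\,dg$ for $j\geq1$.

\begin{prop}\label{prop:good}
For all $j\geq0$ we have
\[
I_c(\Psi_j)=\sum_{i=\max(0,j-2)}^j\Kl_i(c)\qquad\text{and}\qquad\Psi_j(0,-1)=\min(j+1,3).
\]
\end{prop}

\begin{proof}
For $j=0$ this follows from Lemma \ref{lem:DI}, so let $j\geq1$. By the same lemma, the first assertion is equivalent to
\begin{equation}\label{eq:goal}
I_c(\Psi_j)=\bigl(\one_{k\geq-j}+\one_{k\geq\min(j,2)}\bigr)A(c)+\one_{j\geq2}\one_{j+k\geq3}\,B(c).
\end{equation}

By \eqref{def:phij}, for $g\in K$ we have $\omega(g)\phi_j=\int_{\varpi^{-j}\OO}\rho(a(gX)^3)\phi_0\,da$. In particular $\phi_j$ is fixed by the upper triangular matrices in $K$, so
\begin{equation}\label{eq:cosets}
\Psi_j=\int_\OO\omega(n(t)w(1))\phi_j\,dt+\int_{\varpi\OO}\omega(n^-(s))\phi_j\,ds.
\end{equation}
From \eqref{def:rho} we get $\omega(w(1))\phi_j=\one_{\varpi^{-j}\OO\times\OO}$ and
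\begin{equation}\label{eq:lower}
\omega(n^-(s))\phi_j(c,y)=\int_{\varpi^{-j}\OO}\psi(ac+3asy-a^2s^3)\,\one_\OO(c+as^3)\,\one_\OO(y-as^2)\,da.
\end{equation}
By \eqref{eq:unip}, $I_c\circ\omega(n(t))=\psi(3t)I_c$. So the first integral in \eqref{eq:cosets} contributes $\one_{k\geq-j}A(c)$ to $I_c(\Psi_j)$. For $s\in\varpi^j\OO$ the function \eqref{eq:lower} equals $\phi_j$, and these $s$ contribute $\one_{k\geq j}A(c)$.

Let $I^{(r)}$ be the contribution of $v(s)=r$, where $1\leq r<j$. To obtain \eqref{eq:goal} it suffices to show that
\begin{equation}\label{eq:shells}
I^{(1)}=\one_{j+k\geq3}\,B(c),\qquad I^{(r)}=\one_{r=k}\,A(c)\quad(2\leq r<j).
\end{equation}
Substitute $t=-1/s$ and $\xi=-as^2$, so that $ds\,da=dt\,d\xi$. Put $z=ct$, $x=z+\xi$ and $u=y-z$. Then $I^{(r)}=\iiint\psi(\Lambda)\,dy\,d\xi\,dt$, taken over
\[
v(t)=-r,\qquad\xi\in\varpi^{2r-j}\OO,\qquad x\in t\OO,\qquad u+x\in\OO.
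\]
The phase is
\begin{align}
\Lambda&=D(y)/c+t\xi(\xi+3y-z)\label{eq:phase1}\\
&=D(u)/c+t(x^2+3xu+3u^2-3).\label{eq:phase2}
\end{align}

We first show that the region $x\notin\OO$ contributes nothing. Put $b=x/t\in\OO$, $y'=u+x\in\OO$ and $\beta=1/c-1/b$. Then \eqref{eq:phase2} becomes $\Lambda=D(y')/b+\beta D(u)$, and the conditions on $b$ are $q^{-r}<|b|\leq1$ and $|b-c|\leq q^{j-3r}$. Fix $b$ and $y'$. As $t$ varies, $u=y'-bt$ runs uniformly over the set $|u|=q^r|b|>1$. There $D$ maps each ball $u(1+\varpi\OO)$ onto a ball of radius $|u|^3/q$, scaling the measure by a constant. So the integral over $u$ vanishes unless $|\beta u^3|\leq q$.

This inequality gives $|\beta|\leq q^{-2}$. Since $b\in\OO$, it forces $|b|=|c|$ and $0\leq k<r$, and it then reads $|\beta|\leq q^{1-3(r-k)}$. Conversely, if $0\leq k<r$, every $\beta$ in this ball comes from an admissible $b$, because $|b-c|=q^{-2k}|\beta|\leq q^{1+k-3r}\leq q^{j-3r}$. On the ball, $|db/d\beta|$ and $\psi(D(y')/b)$ are constant, while $\psi(\beta D(u))$ is a nontrivial character of $\beta$. The integral over $\beta$ therefore vanishes.

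We may now assume $x,u\in\OO$. The remaining condition is $x\in z+\varpi^{2r-j}\OO$. There are three cases.

\emph{Case $r=1$.} Here $j\geq2$. The range of $x$ is $\OO$ if $j+k\geq3$, and is empty otherwise. Integrate \eqref{eq:phase2} over $t$ and $x$. The result is $\psi(D(u)/c)$ times one less than the number of residues $x$ with $x^2+3xu+3u^2\equiv3$. This factor is $\chi_2(-3(u^2-4))=\chi_2(u^2-4)$, which proves the first formula in \eqref{eq:shells}.

\emph{Case $r\geq2$ and $r>k$.} Since $z\notin\OO$, the range of $x$ is $\OO$ or empty, according to the values of $r$, $j$ and $k$ alone. In \eqref{eq:phase2}, average over translations of $x$ and $u$ by $\varpi^{r-1}\OO$. The form $x^2+3xu+3u^2$ is nondegenerate modulo $\varpi$, so only $x\equiv u\equiv0$ contributes. For such $x$ and $u$, averaging over translations of $t$ by $\varpi^{-1}\OO$ gives zero.

\emph{Case $2\leq r\leq k$.} Now $y,z\in\OO$ and $\xi\in\varpi^e\OO$, where $e=\max(2r-j,0)\leq r-1$. In \eqref{eq:phase1}, average over translations of $y$ by $\varpi^{k-1}\OO$, of $\xi$ by $\varpi^{r-1}\OO$, and of $t$ by $\varpi^{-1}\OO$. The only points that contribute satisfy
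\[
y^2-1+z\xi\equiv0,\qquad2\xi+3y-z\equiv0,\qquad\xi(\xi+3y-2z)\equiv0.
\]
If $\xi\not\equiv0$, the last two congruences give $\xi\equiv-y$ and $z\equiv y$, contradicting the first. So $\xi\equiv0$, $y\equiv\pm1$ and $z\equiv3y$. Thus $z$ is a unit, and $I^{(r)}=0$ unless $r=k$.

If $r=k$, then $dt=q^k\,dz$. The map $z\mapsto z'=z(\xi+3y-z)$ is a measure-preserving bijection from $3y+\varpi\OO$ to $\varpi\OO$. Hence
\[
I^{(k)}=\int_{y\equiv\pm1}\psi(D(y)/c)\,dy\cdot q^k\int_{\varpi^{\max(e,1)}\OO}\int_{\varpi\OO}\psi(\xi z'/c)\,dz'\,d\xi=A(c).
\]
This proves \eqref{eq:shells}, and with it the first assertion.

Finally, $\Psi_j$ is an even function, since it is fixed by $-1\in K$. For large $k$, stationary phase then gives $I_c(\Psi_j)=\Psi_j(0,-1)A(c)$. For even $k\geq2$ we have $A(c)=q^{-k/2}(\psi(2/c)+\psi(-2/c))$, which is nonzero because $q$ is odd. Comparing with \eqref{eq:goal} gives the second assertion.
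\end{proof}

\begin{prop}\label{prop:bad}
Let $\Phi\in C_c^\infty(\tilde H(F_S))$ be anti-genuine and supported in a sufficiently small neighborhood of $\mu_3$. Then there is $\phi\in C_c^\infty(F_S^2)$ such that $I_c(\phi)=J_c(\Phi)$ for all $c\in F_S^\times$, and
\[
\phi(0,-1)=\int_{F_S}\Phi(n(x))\psi(x)\,dx,\qquad\phi(0,1)=0.
\]
\end{prop}

\begin{proof}
On the support of $\Phi$ the entry $a$ is close to $1$. So it is a cube, and the symbol in \eqref{eq:bruhat} is trivial. Changing variables from $d$ to $b$ gives $J_c(\Phi)=\int\Phi_1(a,c)\,\psi((a+a^{-1})/c)\,da$, where
\[
\Phi_1(a,c)=|a|^{-1}\int\Phi\bigl(n^-(c/a)h(a)n(b/a)\bigr)\,\psi(b/a)\,db
\]
is smooth and compactly supported. For $z$ near $1$, put $a=z^3$ and $y=\zeta z+(\zeta z)^{-1}$. This defines an analytic change of variables from $a$ near $1$ to $y$ near $-1$, with $a+a^{-1}=D(y)$. Take $\phi(c,y)=\Phi_1(a,c)\,|da/dy|$. At $y=-1$ the derivative is $3/(\zeta-\zeta^2)$. This is an $S$-unit, so its absolute value in $F_S$ is $1$.
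\end{proof}

\section{Proof of Theorem \ref{thm:identity}}\label{sec:identity}

Put $f^*(g)=\overline{f(g^{-1})}$ and $\Phi=f*f^*$, and let $\phi$ be given by Proposition \ref{prop:bad}. We expand both sides of the identity as sums over $c\in F$, following Mao--Rallis \cite{MR}.

The operator $R(f\otimes e_\dd)R(f\otimes e_\dd)^*$ has kernel $\sum_{\gamma\in H(F)}(\Phi\otimes e_\dd)(g^{-1}\gamma g')$. Hence
\[
\|W_{f,\dd}\|^2=\iint_{(F\bs\A)^2}\sum_{\gamma\in H(F)}(\Phi\otimes e_\dd)\bigl(n(x)\gamma n(x')\bigr)\,\psi(x+x')\,dx\,dx'.
\]
Apply the Bruhat decomposition. An upper triangular $\gamma$ contributes only if its diagonal is $\pm1$, and the support of $\Phi$ excludes $-1$. The unipotent terms give $N(\dd)^{-1}\phi(0,-1)$. By the product formula, the double coset of $w(c)$ gives $J_c(\Phi)\prod_{v\notin S}J_c(e_{v,v(\dd)})$. By Lemma \ref{lem:kloosterman} and Proposition \ref{prop:bad},
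\begin{equation}\label{eq:kuz}
N(\dd)\,\|W_{f,\dd}\|^2=\phi(0,-1)+\sum_{c\in F^\times}I_c(\phi)\prod_{v\notin S}\Kl_{v(\dd)}(c).
\end{equation}
The sum has finitely many nonzero terms.

Now put $\Psi=\phi\otimes\bigotimes_{v\notin S}\Psi_{v,v(\m)}$. The right side of the identity in Theorem \ref{thm:identity} is
\[
\int_{F\bs\A}\sum_{(c,y)\in F^2}\omega(n(t))\Psi(c,y)\,\psi(-3t)\,dt.
\]
By \eqref{eq:unip}, the terms with $c=0$ contribute only when $y^2=1$. For $c\neq0$, the sum over $y$ unfolds the integral to $\int_\A\Psi(c,ct)\psi(c^2t^3-3t)\,dt$, and we substitute $y=ct$. Since $\phi(0,1)=0$, the right side equals
\begin{equation}\label{eq:thetaside}
\phi(0,-1)\prod_{v\notin S}\Psi_{v,v(\m)}(0,-1)+\sum_{c\in F^\times}I_c(\phi)\prod_{v\notin S}I_c(\Psi_{v,v(\m)}).
\end{equation}
By Proposition \ref{prop:good}, this is the sum of \eqref{eq:kuz} over those $\dd$ with $\max(0,v(\m)-2)\leq v(\dd)\leq v(\m)$ for every $v$. This proves Theorem \ref{thm:identity}. \qed

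\section{Proof of Theorem \ref{thm:decay}}\label{sec:decay}

Put $M=N(\m)$, which we may assume is large. The symbol $\star$ denotes a positive exponent depending only on $F$, not always the same one.

Let $x_\m\in G(\A)$ be trivial at $S$ and equal to $\diag(\varpi_v^{-v(\m)},1,1,\varpi_v^{v(\m)})$ at $v\notin S$, in the coordinates $p_i$. Let $\theta$ be the theta function attached to $\phi\otimes\bigotimes_{v\notin S}\phi_{v,0}$, and choose a lift of $x_\m$ to the double cover. Up to a constant of absolute value one,
\begin{equation}\label{eq:translate}
\Theta_{\phi,\m}(g)=\theta(\iota(g)x_\m).
\end{equation}
Let $\mu$ be the invariant probability measure on $[G]=G(F)\bs G(\A)$. Let $\mu_\m$ be the image of the probability measure on $[H]$ under $g\mapsto\iota(g)x_\m$.

We need a height function on $[G]$. A symplectic basis of $V(F)$ determines norms $\|\cdot\|_v$ on $V$ and its exterior powers: maximum norms at finite places, and squares of Hermitian norms at infinite places. If $E\subset V(F)$ is a subspace with basis $b_1,\dots,b_i$, put
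\[
d_x(E)=\prod_v\|x_v^{-1}(b_1\wedge\dots\wedge b_i)\|_v,\qquad
\alpha_i(x)=\max_{\dim E=i}d_x(E)^{-1},\qquad\alpha=\max(\alpha_1,\alpha_2).
\]
We have $\alpha_0=\alpha_4=1$, and $\alpha_3=\alpha_1$ by duality. By the product formula, $d_x(E)\gg1$ for a plane $E$ that is not isotropic. We also have the standard inequality
\begin{equation}\label{eq:submod}
d_x(E\cap E')\,d_x(E+E')\leq d_x(E)\,d_x(E').
\end{equation}

Consider a Siegel set in $G(\A)$ with torus coordinates $|t_1|\gg|t_2|\gg1$. On it $\alpha\asymp|t_1t_2|$, the measure has density $|t_1|^{-4}|t_2|^{-2}$, and $\theta\ll|t_1t_2|^{1/2}$. So the sets $\{\alpha\leq Z\}$ are compact, and
\begin{equation}\label{eq:growth}
\mu(\alpha\geq Z)\ll Z^{-3},\qquad\theta\ll\alpha^{1/2}.
\end{equation}
The second bound also holds for each derivative of $\theta$. Similarly let $\Ht$ be the usual height on $[H]$, comparable to $|a|^2$ at a point of a Siegel set with torus coordinate $h(a)$. The measure of $\{\Ht\geq Z\}$ is $O(Z^{-1})$.

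\begin{prop}\label{prop:equi}
There is $\kappa>0$, depending only on $F$, with the following property. Let $U$ be a smooth function on $[G]$, supported in $\{\alpha\leq Q\}$ and invariant under a principal congruence subgroup whose level has norm at most $Q$. Suppose that $U$ and its derivatives, up to a fixed order depending only on $F$, are bounded by $Q$. Then
\[
|\mu_\m(U)-\mu(U)|\ll M^{-\kappa}Q^\star.
\]
\end{prop}

\begin{proof}
We use \cite[Theorem 1.5]{EMMV}. It applies when $G$ and $H$ are semisimple and simply connected and $\iota(H)$ is a maximal proper subgroup of $G$ over $\bar F$. It states that
\[
|\mu_\m(U)-\mu(U)|\ll\vol(\mu_\m)^{-\kappa}\,\mathcal S(U)\qquad\text{for }U\in C_c^\infty([G]).
\]
Here $\vol(\mu_\m)^{-1}$ is the measure of the set of $g\in H(\A)$ with $x_\m^{-1}\iota(g)x_\m\in\Omega_0$, where $\Omega_0$ is a fixed relatively compact open neighborhood of the identity. The norm $\mathcal S$ is an $L^2$ Sobolev norm of fixed order, weighted by powers of the height and the level \cite[Appendix A]{EMMV}. Thus $\mathcal S(U)\ll Q^\star$.

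In our case $\iota(H)$ is maximal, because $\mathfrak{sp}_4=\Sym^2\oplus\Sym^6$ and $\iota(H)$ is its own normalizer. It remains to show $\vol(\mu_\m)\gg M$. Let $j=v(\m)\geq1$, and suppose $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in H(F_v)$ preserves the lattice spanned by $\varpi^{-j}X^3$, $X^2Y$, $XY^2$ and $\varpi^jY^3$. The images of $X^3$, $Y^3$ and $XY^2$ show that
\[
a,\ d,\ b(3ad-1)\in\OO,\qquad a^2c\in\varpi^j\OO,\qquad v(c)\geq2j/3,\qquad v(b)\geq-2j/3.
\]
If $ad$ were not a unit, then $b\in\OO$ and $ad-bc\in\varpi\OO$, which is impossible. So $ad$ is a unit and $v(c)\geq j$. Then $bc\in\varpi\OO$, so $3ad-1$ is a unit and $b\in\OO$. The set of such $g$ has measure at most $q^{-j}$, as required.
\end{proof}

Equidistribution says little about the part of the orbit that lies very high in the cusp. The next lemma controls that part. Its proof follows \cite[\S5]{EMM}; we need the full range $s<1/2$.

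\begin{lemma}\label{lem:tail}
Let $0<s<1/2$. There is $C>1$, independent of $\m$, such that for all $Z\geq1$,
\[
\int_{\alpha\geq CZ}\alpha^s\,d\mu_\m\ll_sZ^s\,\mu_\m(\alpha\geq Z).
\]
\end{lemma}

\begin{proof}
Work at one infinite place. Let $a=\diag(T^{1/2},T^{-1/2})\in\SL_2(\C)$ with $T>1$, and put $\Av U(x)=\int_{\SU(2)}U(x\,\iota(ka))\,dk$. The measure $\mu_\m$ is invariant under $\Av$.

A nonzero $p\in\Sym^r\C^2$ is a product of linear forms $\ell_i$, and $\|p\|\asymp\prod\|\ell_i\|$. The same holds for every translate of $p$. By H\"older's inequality,
\[
\int_{\SU(2)}\|a^{-1}k^{-1}p\|^{-s}\,dk\ll\|p\|^{-s}\int_0^1\bigl(Tu+T^{-1}(1-u)\bigr)^{-rs}\,du.
\]
The last integral tends to $0$ as $T\to\infty$, provided $0<rs<2$. As representations of $H$ we have $V=\Sym^3$, and the Pl\"ucker vectors of isotropic planes lie in $\Sym^4\subset\wedge^2V$. So we can fix $T$ such that
\begin{equation}\label{eq:contract}
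\int_{\SU(2)}d_{x\iota(ka)}(E)^{-s}\,dk\leq\tfrac14\,d_x(E)^{-s}
\end{equation}
for every $x$ and every isotropic line or plane $E$.

Let $C_1$ bound the factor by which an element $\iota(ka)$ can increase or decrease any $d_x(E)$. Fix $x$ and $i\in\{1,2\}$, and let $E$ attain $\alpha_i(x)$. Suppose first that every other subspace $E'$ of dimension $i$ has $d_x(E')>C_1^2d_x(E)$. Then $E$ attains $\alpha_i$ at all the points $x\iota(ka)$. In this case either \eqref{eq:contract} applies or $\alpha_i(x)\ll1$. Otherwise \eqref{eq:submod} gives $\alpha_1^2\ll\alpha_2$ if $i=1$, and $\alpha_2\ll\alpha_1+1$ if $i=2$. Thus for some $C_2$,
\[
\Av\alpha_1^s\leq\tfrac14\alpha_1^s+C_2\alpha_2^{s/2},\qquad
\Av\alpha_2^s\leq\tfrac14\alpha_2^s+C_2(\alpha_1^s+1).
\]
It follows that $\lambda=\alpha_2^s+4C_2\alpha_1^s$ satisfies $\Av\lambda\leq\frac12\lambda+C_3$ for some $C_3$. Note that $\lambda\asymp\alpha^s$. It is integrable for $\mu_\m$, since $\alpha(\iota(g)x_\m)\ll_\m\Ht(g)^2$ and $2s<1$.

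Let $t\geq2C_3$ and put $\lambda_t=\max(\lambda-t,0)$. Where $\lambda\geq C_1t$, we have $\Av\lambda_t=\Av\lambda-t\leq\frac12\lambda_t$. Where $\lambda<t/C_1$, we have $\Av\lambda_t=0$. In between, $\Av\lambda_t\leq C_1^2t$. Integrating against $\mu_\m$ gives
\[
\mu_\m(\lambda_t)\leq\tfrac12\mu_\m(\lambda_t)+C_1^2\,t\,\mu_\m(\lambda\geq t/C_1).
\]
Now take $t$ to be a large multiple of $Z^s$, and use $\lambda\leq2\lambda_t$ on $\{\lambda\geq2t\}$.
\end{proof}

We next truncate $\theta$. For large $Z$, choose a smooth function $0\leq\chi_Z\leq1$ on $[G]$ that equals $1$ on $\{\alpha\leq Z\}$ and is supported where $\alpha\ll Z$. We may take it invariant under the standard maximal compact subgroup at every finite place, with derivatives bounded independently of $Z$. (Convolve an indicator function with a fixed bump function at infinity.) Put
\[
L=M^\sigma,\qquad Z=L^5,\qquad\theta^Z=\chi_Z\theta,\qquad\Theta^Z(g)=\theta^Z(\iota(g)x_\m).
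\]
Here $\sigma>0$ is chosen, in terms of $F$ alone, so small that each error $M^{-\kappa}L^\star$ below is $O(Z^{-3})$.

Let $\Omega\subset H(\A)$ be a fixed compact set. We claim that
\begin{equation}\label{eq:truncation}
\int_\Omega\bigl|(\theta-\theta^Z)(\iota(g)x_\m)\bigr|\,dg\ll L^{-1}.
\end{equation}
Indeed, apply Proposition \ref{prop:equi} to $\chi_{Z'}$, where $Z'$ is a small multiple of $Z$. With \eqref{eq:growth} this gives $\mu_\m(\alpha\geq Z/C)\ll_CZ^{-3}$ for any fixed $C$. By Lemma \ref{lem:tail} with $s=1/2-\sigma$, the integral of $\alpha^s$ over $\{\alpha\geq Z\}$ against $\mu_\m$ is $O(Z^{-5/2})$. For $g\in\Omega$ we have $\alpha(\iota(g)x_\m)\ll M$, so $\theta\ll\alpha^{1/2}\ll L\alpha^s$ at these points. This proves \eqref{eq:truncation}.

Let $\cL$ be the set of places $l\notin S$ with $l\nmid\m$ and $L\leq q_l\leq2L$. Then $|\cL|\asymp L/\log L$. Let $T_{l,i}$ be $q_l^{-i}$ times the Hecke operator of $H(F_l)$ attached to $K_l\diag(\varpi_l^i,\varpi_l^{-i})K_l$. For $i\geq1$ this double coset contains $(q_l+1)q_l^{2i-1}$ cosets. The operators are self-adjoint, and on $K_l$-invariant vectors
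\begin{equation}\label{eq:hecke}
1+q_l^{-1}=T_{l,1}^2-T_{l,2}-(1-q_l^{-1})T_{l,1}.
\end{equation}
Similarly $T_{l,2}^2$ is a combination of $T_{l,0},\dots,T_{l,4}$ with bounded coefficients.

\begin{lemma}\label{lem:bessel}
For $i=1,2$ and all $u\in L^2([H])$, we have $\sum_{l\in\cL}|\langle T_{l,i}\Theta^Z,u\rangle|^2\ll\|u\|^2$.
\end{lemma}

\begin{proof}
It suffices to show that the Gram matrix of the vectors $T_{l,i}\Theta^Z$ has bounded operator norm. Let the Hecke operators act on $\theta^Z$ through $\iota$. They commute with translation by $x_\m$, since $l\nmid\m$. So the $(l,l')$ entry is $\mu_\m(U)$, where
\[
U=T_{l,i}\theta^Z\cdot\overline{T_{l',i}\theta^Z}.
\]
This product descends from the double cover to $[G]$. It satisfies the hypotheses of Proposition \ref{prop:equi} with $Q\ll L^\star$. By \eqref{eq:growth}, $\theta$ is square integrable for $\mu$ and $\|\theta-\theta^Z\|\ll Z^{-1}$. The operators have norm $O(L^2)$. Hence
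\[
\mu_\m(U)=\langle T_{l,i}\theta,T_{l',i}\theta\rangle_\mu+O(L^4Z^{-1}+M^{-\kappa}L^\star)
=\langle T_{l,i}\theta,T_{l',i}\theta\rangle_\mu+O(L^{-1}).
\]

The vector $\phi_{l,0}$ generates the even local Weil representation, which is irreducible. So at the places $l$ and $l'$, the matrix coefficients of $\theta$ are $\|\theta\|^2$ times those of $\phi_{l,0}\otimes\phi_{l',0}$. The element $\diag(a,a^{-1})$ acts by $\phi(c,y)\mapsto|a|^2\phi(a^3c,ay)$, up to a scalar of absolute value one. Its matrix coefficient on $\phi_{l,0}$ at $a=\varpi_l^r$ therefore has absolute value $q_l^{-2r}$. This gives
\[
|\langle T_{l,r}\phi_{l,0},\phi_{l,0}\rangle|\leq2q_l^{-r}\qquad(r\geq0).
\]
Consequently $\langle T_{l,i}\theta,T_{l',i}\theta\rangle_\mu\ll L^{-2}$ for $l\neq l'$. For $l=l'$ it is $O(1)$, by the Hecke relations. The Gram matrix thus has $O(L)$ rows, diagonal entries $O(1)$, and other entries $O(L^{-1})$.
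\end{proof}

We now prove Theorem \ref{thm:decay}. By the theorem of Dixmier--Malliavin \cite{DM}, a smooth vector in a Fr\'echet representation of a Lie group is a finite sum of vectors obtained by applying smooth compactly supported functions. Using this twice, we may replace $\phi$ by $\omega(f_1)\omega(f_2)\phi$ with $f_1,f_2\in C_c^\infty(H(F_S))$. Extend $f_1$ and $f_2$ to $H(\A)$ by the characteristic function of $K^S$.

Define a function $P$ on $[H]$ by
\[
\langle u,P\rangle=\int_{F\bs\A}(R(f_1)u)(n(t))\,\psi(-3t)\,dt.
\]
It is bounded, compactly supported, $K^S$-invariant, orthogonal to the constants, and independent of $\m$. The period to be bounded is $\langle R(f_2)\Theta_{\phi,\m},P\rangle$. By \eqref{eq:translate} and \eqref{eq:truncation}, it is enough to prove
\begin{equation}\label{eq:final}
\langle R(f_2)\Theta^Z,P\rangle\ll L^{-1/4}.
\end{equation}

Apply \eqref{eq:hecke} to $\Theta^Z$ and sum over $l\in\cL$. This gives
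\begin{equation}\label{eq:amplified}
|\cL|\cdot|\langle R(f_2)\Theta^Z,P\rangle|\leq
\sum_{l\in\cL}|\langle R(f_2)T_{l,1}\Theta^Z,T_{l,1}P\rangle|
+\sum_{i=1}^2\sum_{l\in\cL}|\langle T_{l,i}\Theta^Z,R(f_2)^*P\rangle|.
\end{equation}
By Lemma \ref{lem:bessel}, the double sum is $O(|\cL|^{1/2})$.

For the first sum we need a bound on $T_{l,1}P$. The function $P$ lies in the sum of the cuspidal and continuous spectra. There the eigenvalues of $T_{l,1}$ are $z+z^{-1}+1-q_l^{-1}$, where $z$ is the ratio of the two Satake parameters of a unitary Eisenstein or cuspidal representation of $\GL_2$. Blomer--Brumley \cite{BB} bound each cuspidal Satake parameter, and its inverse, by $q_l^{7/64}$. Hence $\|T_{l,1}P\|\ll L^{7/32}$. Moreover, all the $T_{l,1}P$ are supported in one set $\Omega_L$ on which $\Ht\ll L^2$.

Write $R(f_2)u(g)=\langle u,k_g\rangle$, where $k_g(g')=\sum_\gamma\overline{f_2(g^{-1}\gamma g')}$. The number of $\gamma\in H(F)$ with $g^{-1}\gamma g$ in a fixed compact set is $O(\Ht(g))$, so $\|k_g\|^2\ll\Ht(g)$. Lemma \ref{lem:bessel} with $u=k_g$ gives
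\[
\sum_{l\in\cL}\int_{\Omega_L}|R(f_2)T_{l,1}\Theta^Z(g)|^2\,dg\ll\int_{\Omega_L}\Ht(g)\,dg\ll\log L.
\]
By Cauchy--Schwarz, the first sum in \eqref{eq:amplified} is $O(|\cL|^{1/2}L^{7/32}(\log L)^{1/2})$. Dividing by $|\cL|$, we obtain the bound $L^{-9/32}\log L$. This proves \eqref{eq:final}, and hence Theorem \ref{thm:decay} with $\eta=\sigma/4$. \qed

\section{Whittaker coefficients}\label{sec:whittaker}

We now combine the two theorems and translate the result into classical language.

\begin{theorem}\label{thm:main}
There is $\delta>0$, depending only on $F$, such that for every anti-genuine $f\in C_c^\infty(\tilde H(F_S))$ and all $\m$,
\[
\|W_{f,\m}\|\ll_fN(\m)^{-1/4-\delta}.
\]
\end{theorem}

\begin{proof}
By a partition of unity, $R(f)$ is a finite sum of operators $R(f_i)R(g_i)$, with $g_i\in\tilde H(F_S)$ and $f_i$ supported near $\mu_3$. The $R(g_i)$ are unitary, so we may assume that Theorem \ref{thm:identity} applies to $f$. Every term on the left of that identity is nonnegative. Keeping only $\dd=\m$ and using Theorem \ref{thm:decay}, we get $N(\m)\|W_{f,\m}\|^2\ll N(\m)^{1/2-\eta+\epsilon}$. Take $\delta=\eta/3$.
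\end{proof}

The cover splits uniquely over $H(F_\infty)$. For $m\in F^\times$, choose square roots at the infinite places and put $t_m=\diag(m^{-1/2},m^{1/2})\in H(F_\infty)$.

\begin{corollary}\label{cor:fixed}
Let $K'\supset K^S$ be a compact open subgroup of the finite part of $\tilde H(\A)$, and let $f_\infty\in C_c^\infty(H(F_\infty))$. For all $K'$-invariant $u\in L^2_{\mathrm{gen}}$ and all nonzero integers $m\in F$ prime to $S$,
\[
N(m)^{1/2}\int_{F\bs\A}(R(f_\infty)u)(n(x)t_m)\,\psi(-mx)\,dx\ll_{K',f_\infty}N(m)^{1/4-\delta}\,\|u\|.
\]
\end{corollary}

\begin{proof}
Let $\tau_m$ be conjugation by $\diag(m,1)^{-1}$, and put $u_m(g)=u(\tau_m(g)t_m)$. Then $u_m\in L^2_{\mathrm{gen}}$ has the same norm as $u$, and it is invariant under $K_{v,v(m)}$ for $v\notin S$. At the finite places of $S$ the element $m$ is a unit, so $u_m$ is invariant there under a compact open subgroup $K''$ independent of $m$. At infinity $\tau_m$ is conjugation by $t_m$, so $u\mapsto u_m$ commutes with $R(f_\infty)$. Let $f$ be the product of $f_\infty$ and the idempotent of $K''$. Since $\tau_m(n(x))=n(x/m)$, the integral is $W_{f,(m)}(u_m)$. Now apply Theorem \ref{thm:main}.
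\end{proof}

By \cite{DM}, every cusp form is a finite sum of functions $R(f_\infty)u$. The left side of Corollary \ref{cor:fixed} is the normalized $m$th coefficient, so we have proved \eqref{eq:main}.

Finally let $F=\Q(\zeta)$, and put $e(z)=\exp(2\pi i(z+\bar z))$. Let $\Gamma$ be a congruence subgroup contained in $\Gamma(3)\subset\SL_2(\Z[\zeta])$. It carries Kubota's character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto(c/a)_3$. A Maass cusp form on hyperbolic $3$-space with this character has an expansion
\[
u(z,y)=\sum_{m\neq0}a(m)\,yK_{ir}(4\pi|m|y)\,e(mz).
\]
Here $|m|=N(m)^{1/2}$ is the ordinary modulus. Kubota's Dirichlet series is
\[
\cG(s,m)=\sum_{c\equiv1\ (3)}\frac{g(m,c)}{N(c)^s},\qquad g(m,c)=\sum_{d\bmod c}\Bigl(\frac dc\Bigr)_3e\Bigl(\frac{md}c\Bigr).
\]
It converges for $\Re s>3/2$ and continues meromorphically. On its central line $\Re s=1$, the convexity bound in $m$ is $N(m)^{1/4+\epsilon}$ \cite{Pa,HBP}.

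\begin{corollary}\label{cor:classical}
Let $m\in\Z[\zeta]$ be prime to $6$.
\begin{enumerate}[(i)]
\item If $m$ is also prime to the level of $\Gamma$, then $a(m)\ll_uN(m)^{1/4-\delta}$.
\item For $t$ in a fixed compact interval and any $\epsilon>0$, we have $\cG(1+it,m)\ll N(m)^{1/4-\delta+\epsilon}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By strong approximation, a function with Kubota's character lifts to a genuine function on $H(F)\bs\tilde H(\A)$, for a suitable embedding of $\mu_3$. The lift is invariant under $\SU(2)$ and a compact open subgroup $K'$. Take $\psi_\infty=e$, and let $S$ consist of the places dividing $6\infty$ or the level.

Choose $y_0$ with $K_{ir}(4\pi y_0)\neq0$. Take a bi-$\SU(2)$-invariant test function whose spherical transform is nonzero at $r$, and let $f_\infty$ be its left translate by $\diag(y_0^{1/2},y_0^{-1/2})$. The left side of Corollary \ref{cor:fixed} is then a fixed nonzero multiple of $a(m)$. This proves (i).

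For (ii), let $E(z,y;s)$ be the Eisenstein series for $\Gamma(3)$ at the cusp $0$ \cite{Ku,Pa}. Explicitly, it is the sum of $(b/a)_3\,y^s(|az+b|^2+|ay|^2)^{-s}$ over coprime $a\equiv1$, $b\equiv0\pmod3$. Its $m$th Fourier coefficient is a constant times
\[
(2\pi)^s\,\Gamma(s)^{-1}\,|m|^{s-1}\,\cG(s,m)\,yK_{s-1}(4\pi|m|y).
\]
Let $I$ be a compact interval in $t\geq0$ or in $t\leq0$. The map $\varphi\mapsto\int_I\varphi(t)E(\,\cdot\,;1+it)\,dt$ is a multiple of an isometry from $L^2(I)$ into $L^2_{\mathrm{gen}}$. Choose $y_0$ and $f_\infty$ as above, now for all $t\in I$ at once. Applying Corollary \ref{cor:fixed} to these wave packets and using duality, we get
\begin{equation}\label{eq:meansquare}
\int_I|\cG(1+it,m)|^2\,dt\ll N(m)^{1/2-2\delta}.
\end{equation}
In a complex neighborhood of $1+iI$, the Eisenstein series is holomorphic and of uniformly moderate growth. So there $\cG(s,m)\ll N(m)^{C}$ for some $C$. By Cauchy's formula, every derivative is $O(N(m)^C)$ on $1+iI$. The interpolation inequality
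\[
\|\cG\|_{L^\infty(I)}\ll_k\|\cG\|_{L^2(I)}^{1-1/(2k)}\,\|\cG\|_{H^k(I)}^{1/(2k)},
\]
with $k$ large, now deduces (ii) from \eqref{eq:meansquare}.
\end{proof}

\begin{remark}
Since $\psi$ is arbitrary, part (i) also holds for the coefficients $a(m_0m)$, where $m_0\in F^\times$ is fixed and $m$ is prime to $m_0$ as well. We have not computed $\delta$, which depends on the exponent in \cite{EMMV} and is presumably very small. It cannot exceed $1/12$ in Theorem \ref{thm:main}, because the cubic theta function has coefficients of size $N(m)^{1/6}$ at cubes \cite{Pa}. Theorem \ref{thm:identity} is special to the triple cover, and we have no result for covers of higher degree.
\end{remark}

\end{document}
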